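\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title[Topological rigidity of dispersing billiards]{The topological dynamics of a dispersing billiard determines its Riemannian metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study billiards on compact surfaces with variable nonpositive curvature, strictly concave boundary and finite horizon. We prove that every homeomorphism conjugating two such collision maps is induced by a homothety. No length or multiplier is assumed to be preserved. The main step compares two descriptions of the conjugacy along the curve of grazing collisions, one given by the future and the other by the past.
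\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A familiar lesson of hyperbolic dynamics is that\\

\noindent {\it Topological equivalence forgets geometry.}\\

The geodesic flows of any two negatively curved metrics on a closed surface are orbit equivalent (see Gromov \cite{gromov}). To recover the metric one has to keep track of time. This is the marked length spectrum rigidity of Otal \cite{otal} and Croke \cite{croke}. See also Croke, Fathi and Feldman \cite{cff}, and Guillarmou, Lefeuvre and Paternain \cite{glp}.

For billiards one hopes for more. A question attributed to Guillemin asks whether two convex tables with topologically conjugate collision maps are similar. The answer is yes if one table is a disc, by Bialy \cite{bialy}, or if both are ellipses, by Kaloshin and Koudjinan \cite{kk}. See Kaloshin and Sorrentino \cite{kaso} and Fierobe \cite{fierobe} for smooth conjugacies.

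The question makes equally good sense for the dispersing billiards of Sinai \cite{sinai}. Rigidity has been studied there through lengths. See B\'alint, De Simoi, Kaloshin and Leguil \cite{bdkl} and De Simoi, Kaloshin and Leguil \cite{dkl} for open billiards. The closest work is by Finamore and Leguil \cite{fl}. They show that a finite horizon table on the flat torus is determined by the marked length spectrum of its double, and they ask whether symbolic data would be enough.

Rigidity without lengths is known for polygons. See Bobok and Troubetzkoy \cite{bt}, Duchin, Erlandsson, Leininger and Sadanand \cite{dels} and Calderon, Coles, Davis, Lanier and Oliveira \cite{ccdlo} in the Euclidean case, and Erlandsson, Leininger and Sadanand \cite{els} in the hyperbolic case. There the curvature is constant and only finitely many parameters are unknown.

In this work the unknown is an arbitrary metric of nonpositive curvature, and the underlying surface is not given either. We prove that\\

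\noindent {\it The topological conjugacy class of a dispersing billiard map determines the Riemannian metric of the table up to a constant factor.}\\

The precise statement is Theorem \ref{main}. It needs no genericity, analyticity, symmetry or closeness assumption.

\part{Outline of the argument}

This part is informal, and the proofs do not depend on it.

\section{One curve, two dynamics}

A conjugacy $h$ preserves the curve $S$ of grazing collisions, and both the collision map and its inverse expand this curve. So for a small interval $I$ around $p\in S$, the quantity $\log(|h(I)|/|I|)$ is roughly a Birkhoff sum along the future of $p$, and also a Birkhoff sum along its past. More is true: the whole graph of $h$ near $p$ can be magnified with either dynamics, and the two pictures agree. Such magnifications are the sceneries of Bedford and Fisher \cite{bf}. Hochman \cite{hochman} used sceneries to compare different expanding maps.

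If $h$ is singular, its magnifications have no nontrivial symmetries close to the identity. As in Nakai \cite{nakai} and Rebelo \cite{rebelo}, such symmetries would generate a flow, and the flow would make $h$ smooth. It follows that grazing orbits with a common future have only finitely many pasts. See Proposition \ref{finite}.

\section{The key point: the grazing curve is not a mirror}

So far there is no contradiction. On the curve of perpendicular collisions the future does determine the past, since time reversal fixes that curve. We have to exclude a hidden reversing symmetry that fixes $S$.

To detect such a symmetry we expand holonomies to second order. This is the order at which Anosov foliations become irregular (see Hurder and Katok \cite{hk}). We obtain an affine symmetry of $h$ between a stable and an unstable manifold. Like any reflection, it exchanges the two sides of its mirror. See Proposition \ref{affine}.

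But on one side of $S$ the orbits miss the obstacle, and on the other they hit it and distances undergo a square root. Exchanging the sides would force $h$ to commute asymptotically with $t\mapsto t^4$ at a typical point, which a singular conjugacy cannot do. The idea that tangencies produce topological invariants goes back to Palis \cite{palis}.

Hence $h$ preserves the Liouville measure, and Otal's method recovers the metric.

\part{Dispersing billiards}

\section{The class of dispersing tables}

A {\it dispersing table} is a compact connected oriented $C^\infty$ Riemannian surface $(Q,g)$ such that
\begin{itemize}
\item the Gaussian curvature $K$ is nonpositive,
\item $\partial Q$ is nonempty and strictly concave, with curvature $\kappa>0$,
\item geodesic segments in $Q$, possibly tangent to $\partial Q$, have bounded length.
\end{itemize}

Let $M=\partial Q\times[-\pi/2,\pi/2]$ be the set of unit vectors on $\partial Q$ that do not point outwards. Its coordinates are the arclength $s$ and the angle $\varphi$ with the normal. The {\it collision map} $T\colon M\to M$ follows the geodesic to its next contact with $\partial Q$ and reflects. Tangencies count as contacts, so $T$ is a bijection. It preserves the form $\omega=\cos\varphi\,ds\wedge d\varphi$, which orients $M$, and the associated probability $\mu$. For $n\geq 0$ let
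$$S=\partial M,\qquad S_{\pm n}=\bigcup_{i=0}^nT^{\mp i}S.$$
Primes always refer to a second table, and dots denote derivatives.

\begin{theorem}[Topological rigidity]\label{main}
Let $(Q,g)$ and $(Q',g')$ be dispersing tables and let $h\colon M\to M'$ be a homeomorphism. Then these three conditions are equivalent.
\begin{itemize}
\item[A.] $h\circ T=T'\circ h$.
\item[B.] $h\circ T=T'\circ h$ and $h_*\mu=\mu'$.
\item[C.] There are a diffeomorphism $F\colon Q\to Q'$ and $c>0$ such that $F^*g'=c^2g$ and $h=c^{-1}DF$ on $M$.
\end{itemize}
\end{theorem}

Clearly $C\implies A$. We prove $A\implies B$ in Section \ref{secAB} and $B\implies C$ in Section \ref{secBC}. From now on $h$ satisfies A. Since $h(\partial M)=\partial M'$, we have $h(S_n)=S'_n$ for all $n\in\mathbb Z$.

\subsection{Hyperbolicity and singularities}\label{facts}
With the usual signs, a tangent vector $(ds,d\varphi)$ is the Jacobi field
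$$(J,\dot J)=(\cos\varphi\,ds,\ \pm\kappa\,ds+d\varphi),$$
with $-$ just before the collision and $+$ just after it. So $\omega=dJ\wedge d\dot J$. A vector is {\it increasing} if $ds\,d\varphi\geq0$ and {\it decreasing} if $ds\,d\varphi\leq 0$. We use the same words for curves and for pairs of nearby points. Let $d$ be the distance defined by the norm $\kappa|ds|+|d\varphi|$. The length of a short monotone curve equals the distance between its endpoints.

We use the following classical facts and their time reversals. For flat tables see \cite{sinai} and Chernov and Markarian \cite[Chapters 4--6]{cm}. The first three use only the Jacobi equation and the local geometry of a tangency. The ergodic theory was extended to surfaces without focal points by Vetier \cite{vetier} and by Kr\'amli, Sim\'anyi and Sz\'asz \cite{kss}.

\begin{itemize}
\item {\bf (Expansion)} $DT$ maps increasing vectors $v$ to increasing vectors, with slopes in a compact subset of $(0,\infty)$. There is $c_0>0$ such that
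\begin{equation}\label{exp}
\|D_xT\,v\|\geq\Big(1+\frac{c_0}{\cos\varphi(Tx)}\Big)\|v\|\geq\Lambda\|v\|,\qquad \Lambda=1+c_0.
\end{equation}
Indeed $\|v\|=|\dot J|$ after a collision, $|\dot J|$ does not decrease in flight, and the next collision adds $2\kappa|J|/\cos\varphi$ to it.

\item {\bf (Singular curves)} For $n\geq1$ the set $S_n\setminus S$ is a finite union of strictly decreasing curves. Each of them extends inside $S_n$ to a decreasing curve with both ends on $S$. A sufficiently short increasing curve, depending on $n$, is cut by $S_n$ into $O(n)$ pieces. This is Bunimovich's bound \cite{bsc}. It holds because the flow carries the sectors around a point to disjoint sectors bounded by increasing curves, and each new tangency cuts at most two of them.

\item {\bf (Square roots)} Locally, each branch of $T$ is a smooth function of $x$ and $\sqrt{b(x)}$, where $b$ is smooth and $\cos\varphi(Tx)\asymp\sqrt{b(x)}$.

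\item {\bf (Ergodic properties)} The measure $\mu$ is ergodic. The {\it stable manifolds} are the components of $M\setminus\bigcup_{n\geq0}S_n$. They are points or decreasing curves. Let $W$ be a smooth increasing curve. If $\mu(X)=1$, then the stable manifold of Lebesgue almost every point of $W$ meets $X$. The stable manifolds through a null subset of $W$ fill a $\mu$-null set. Stable holonomies between such curves are continuous and preserve null sets.
\end{itemize}

By (\ref{exp}), the points whose forward orbit meets $S$ are dense in every increasing curve.

\begin{lemma}\label{direction}
Let $z\in M\setminus S$.
\begin{itemize}
\item[A.] Suppose the forward orbit of $z$ misses $S$. There is a unique line $E^s(z)$ whose forward images are all decreasing, and $E^s$ is continuous on its domain. If $x_j\neq y_j$ tend to $z$ and lie on a common stable manifold, then the direction of the chord $[x_j,y_j]$ tends to $E^s(z)$.
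\item[B.] Suppose the forward orbit of $z$ meets $S$ only at $q=T^kz$. Let $c$ be a smooth increasing curve with $c(0)=z$. On one side of $0$, the {\rm hit side}, we have $T^kc(t)\to q$ as $t\to 0$. On the other, the {\rm miss side}, we have $T^kc(t)\to Tq$. If the hit side is $t>0$, then
$$t\mapsto T^{k+1}c(t^2)\quad\text{and}\quad t\mapsto T^kc(-t)$$
extend to smooth regular increasing curves for small $t\geq0$, and they leave $Tq$ into the same quadrant.
\item[C.] In case {\rm B}, the line $E^s(c(t))$ has two different one-sided limits at $t=0$. From the miss limit to the hit limit it turns clockwise through decreasing directions.
\end{itemize}
The time reversed statements hold, except that $E^u$ turns counterclockwise.
\end{lemma}

\begin{proof}
Pull back the cone of decreasing vectors by $D_zT^n$. These cones are nested, and they shrink to a line by (\ref{exp}) and the invariance of $\omega$. Every limit of chords as in A, or of nearby stable directions, lies in all of them. This proves A.

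For B, let $J>0$ mean away from the obstacle at $q$. On the miss side the variation of the geodesic has $J>0$ and $\dot J>0$ at $q$. On the hit side the reflected geodesic depends smoothly on the square root of the parameter, and its variation has $J=0$ and $\dot J>0$ at $q$. Both variations have $J>0$ and $\dot J>0$ at the next collision.

For C, note that the Jacobi field given by $E^s(Tq)$ has finite negative slope $\dot J/J$ at $q$. This gives the miss limit. On the hit side, pulling back through the collision subtracts $2\kappa/\cos\varphi$ from the slope, so the slope tends to $-\infty$. The rest of the way back to $z$ preserves orientation and decreasing directions. Finally, time reversal reverses the orientation of $M$.
\end{proof}

\section{H\"older regularity of conjugacies}

\begin{proposition}\label{holder}
The maps $h$ and $h^{-1}$ are $\alpha$-H\"older for some $\alpha\in(0,1]$.
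\end{proposition}

\begin{proof}
By symmetry it is enough to consider $h$. Let $\Omega$ be its modulus of continuity, and use the same $c_0$ for both tables. The square root property gives $C\geq 2$ such that
\begin{equation}\label{upper}
d(Tx,Ty)\leq\frac{C\,d(x,y)}{\max\{\cos\varphi(Tx),\ \cos\varphi(Ty),\ \sqrt{d(x,y)}\}}
\end{equation}
for nearby points on the same branch.

We choose constants in the following order. Take $n$ so that short horizontal or vertical segments in $M\setminus S$ are cut by $S_n\cup S_{-n}$ into at most $\Lambda^{n/2}/2$ pieces. Take a small $\eta\leq c_0/(2C^2\Lambda)$, and a small $\delta_0$ with $\Omega(\delta_0)\leq\eta/2$. Take $\delta_1$ so that segments of length $\delta_1$ are short in the sense above, and so that the first $n$ iterates of $\delta_1$ under $t\mapsto C\sqrt t$ are at most $\delta_0$. Finally take $\alpha\leq 1$ with
$$\delta_1^\alpha\geq1/2,\qquad (C^2/\delta_0)^\alpha\leq\Lambda^{1/2}.$$

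We claim that $\Omega(\delta)\leq\eta\delta^\alpha$ for $\delta\leq\delta_0$. This holds on $[\delta_1,\delta_0]$. So it suffices to prove it at $\delta<\delta_1$, assuming it on $[2\delta,\delta_0]$.

Let $x,y$ lie in one piece of a horizontal or vertical segment of length at most $\delta$. Suppose the pair $hx,hy$ is increasing; otherwise we use $T^{-1}$. Singular curves extend to $S'$, so the segment $[hx,hy]$ misses $S'_n$. Define $e_0=\delta$ and, for $1\leq j\leq n$,
$$m_j=\max\{\cos\varphi(T^jx),\ \cos\varphi(T^jy),\ \sqrt{e_{j-1}}\},\qquad e_j=Ce_{j-1}/m_j.$$
By (\ref{upper}) we have $d(T^jx,T^jy)\leq e_j$, and $e_j\in[2\delta,\delta_0]$. In particular the first $n$ images of $[hx,hy]$ are short increasing curves.

The $j$th step expands this curve by at least $\Lambda^{1/2}(C/m_j)^\alpha$. If $Cm_j>\delta_0$, this follows from the choice of $\alpha$. Otherwise $T^jx$ and $T^jy$ are within $Cm_j\in[2\delta,\delta_0]$ of $S$. Then $\cos\varphi\leq2\eta(Cm_j)^\alpha$ on the $j$th image, and we use (\ref{exp}) and the choice of $\eta$. Therefore
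$$d(hx,hy)\leq\Lambda^{-n/2}(\delta/e_n)^\alpha\,\Omega(e_n)\leq\Lambda^{-n/2}\eta\delta^\alpha.$$
Summing over the pieces of one horizontal and one vertical segment proves the claim.
\end{proof}

\section{Conjugacies at small scales}

\subsection{Charts}
By Proposition \ref{holder}, the ergodic measure $h_*\mu$ gives mass $O(\delta^\alpha)$ to the $\delta$-neighbourhood of $S_1'\cup S'_{-1}$. Each derivative of the collision maps blows up at most polynomially at the singularities. So Pesin theory with singularities applies to $(T,\mu)$ and to $(T',h_*\mu)$. See Katok and Strelcyn \cite{ks} and Lima and Matheus \cite{lm}. Since $\omega$ and $\omega'$ are invariant, the Lyapunov exponents have the form $\pm\chi$ and $\pm\chi'$, with $\chi,\chi'>0$. Put
$$\beta=\chi'/\chi,\qquad\gamma=\tfrac12\min\{\alpha,\beta\}.$$
Fix $\eps>0$, small in terms of $\alpha$, $\chi$, $\chi'$ and $\Lambda$.

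There are an invariant set $X$ with $\mu(X)=1$ and orientation preserving smooth charts $\Phi_x$, centred at the points $x\in X$, with the following properties. The set $\Phi_x([-1,1]^2)$ misses $S_1\cup S_{-1}$. The $C^4$ norms of $\Phi_x^{\pm1}$ are bounded by a measurable function that changes by a factor at most $e^\eps$ under $T^{\pm1}$. On $[-1,1]^2$ we have
\begin{equation}\label{normal}
\Phi_{Tx}^{-1}\,T\,\Phi_x(u,y)=\big(a_xu\,(1+yR_x(u,y)),\ b_xy\,(1+uR^*_x(u,y))\big),
\end{equation}
where
$$\big|\log|a_x|-\chi\big|\leq\eps,\quad\big|\log|b_x|+\chi\big|\leq\eps,\quad \|R_x\|_{C^2},\ \|R^*_x\|_{C^2}\leq\eps.$$
The symmetric formula holds for $T^{-1}$. To obtain these charts from the Lyapunov charts, straighten the two local invariant manifolds, linearize the dynamics along them (see Kalinin and Sadovskaya \cite{kasa}) and rescale.

The images of $\{y=0\}$ and $\{u=0\}$ are the {\it unstable axis} and the {\it stable axis} of $x$. Since $\Lambda>e^\eps$, a point on the stable manifold of $x$ has its $n$th iterate on the stable axis of $T^nx$ for all large $n$. Write
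$$A_n=a_xa_{Tx}\cdots a_{T^{n-1}x},\qquad B_n=b_xb_{Tx}\cdots b_{T^{n-1}x}.$$
Then $A_nB_n>0$ is the ratio of the densities of $\omega$ at the centres of two charts.

Let $\Phi_x'$ be such charts for $T'$, centred at $hx$. By Proposition \ref{holder} we may shrink the $\Phi_x$ so that $h\Phi_x([-1,1]^2)\subset\Phi'_x([-1/4,1/4]^2)$. Each axis consists of the points that stay in the charts forever in one time direction. So there are continuous injective functions $\phi_x^\pm$ on $[-1,1]$ such that
$$h\Phi_x(u,0)=\Phi'_x(\phi^+_x(u),0),\qquad h\Phi_x(0,y)=\Phi'_x(0,\phi^-_x(y)).$$
They satisfy
\begin{equation}\label{scale}
\phi^+_{T^nx}(A_nu)=A_n'\phi_x^+(u),\qquad\phi^-_{T^nx}(B_ny)=B'_n\phi^-_x(y).
\end{equation}
Together with the H\"older continuity of $h^{-1}$, this gives
\begin{equation}\label{lower}
|\phi^\pm_x(u)|\geq|u|^{\beta+\gamma/2}\quad\text{for small }u.
\end{equation}

A {\it block} is a compact subset of $X$ on which the bounds for the charts are uniform and both families of charts vary continuously in $C^4$. On a block, $\phi_x^\pm$ varies continuously in the uniform norm. By Lusin's theorem there are blocks of measure arbitrarily close to one.

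\subsection{Iterating a curve}

\begin{lemma}\label{curve}
Let $c$ be a smooth curve that crosses the stable axis of $x$ transversally at $c(0)=\Phi_x(0,y)$, with $|y|<1$. There is $\lambda\neq0$, with the sign of the horizontal component of $\dot c(0)$, such that the following holds. If $u$ is small and $|\lambda A_nu|\leq1/2$, then the first $n$ iterates of $c(u)$ stay in the charts and
\begin{equation}\label{expansion}
\Phi_{T^nx}^{-1}T^nc(u)=\Big(\lambda A_nu\,e^{k_nu+B_nZ_n(A_nu)},\ B_n\,(y+o(1))\,P_n(\lambda A_nu)\Big).
\end{equation}
Here $k_n=O(e^{3\eps n})$, and $o(1)$ tends to zero uniformly as $n\to\infty$. The functions $Z_n$ and $P_n$ are bounded in $C^1$. Moreover $P_n$ takes values in $[1/2,2]$ and does not depend on $c$.

The constants are uniform for curves that are $C^3$-close to $u\mapsto\Phi_x(u,0)$ in the chart, and $\lambda\to1$ as $c$ tends to this curve.
\end{lemma}

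\begin{proof}
Let $(u_j,y_j)$ be the coordinates of $T^jc(u)$. While they stay in the square, $\sum|u_j|$ and $\sum|y_j|$ are bounded in terms of $\chi$. So (\ref{normal}) gives
$$u_j=A_ju_0(1+O(\eps)),\qquad y_j=B_jy_0(1+O(\eps)).$$
This determines how long the orbit stays in the charts. We claim that
\begin{equation}\label{der}
|\partial_u^iu_j|\leq C|A_j|^i,\qquad|\partial_u^iy_j|\leq C|B_j||A_j|^i,\qquad i=1,2.
\end{equation}
Let $\xi_j=|\partial_u^iu_j|/|A_j|^i$ and $\eta_j=|\partial^i_uy_j|/(|B_j||A_j|^i)$. For $i=1$, differentiating (\ref{normal}) gives
$$\xi_{j+1}\leq\xi_j+C|B_j|(\xi_j+\eta_j),\qquad\eta_{j+1}\leq e^{-\chi/2}\eta_j+C\xi_j.$$
For $i=2$, using the case $i=1$, it gives
$$\xi_{j+1}\leq e^{-\chi/2}\xi_j+C|B_j|\eta_j+C,\qquad\eta_{j+1}\leq e^{-\chi/2}\eta_j+C\xi_j+C.$$
Since $\sum|B_j|<\infty$, these sequences are bounded. This proves (\ref{der}).

Now $u_n=A_nu_0\exp\sum_{j<n}\sigma_j$, where $\sigma_j=\log(1+y_jR_{T^jx}(u_j,y_j))$. By (\ref{der}) we have $|\partial_u^i\sigma_j|\leq C|B_j||A_j|^i$ for $0\leq i\leq2$. So the sum at $u=0$ converges with error $O(B_n)$. Its first derivative is $O(ne^{2\eps n})$ and its second derivative is $O(B_nA_n^2)$. Taylor's formula gives the first coordinate in (\ref{expansion}), with $\lambda=\dot u_0(0)\exp\sum_{j\geq0}\sigma_j(0)$.

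For the second coordinate put $w_j=wA_j/A_n$ and
$$P_n(w)=\prod_{j<n}\big(1+w_jR^*_{T^jx}(w_j,0)\big).$$
If $w=u_n$, then $u_j=w_j(1+O(B_j))$. So replacing $(u_j,y_j)$ by $(w_j,0)$ in the product that gives $y_n$ causes a relative error $O(\sum_{j<n}|w_jB_j|)$, which tends to zero.
\end{proof}

\begin{lemma}\label{germ}
Let $c$ be as in Lemma \ref{curve}. Suppose that $h\circ c=c'\circ f$, where $f(0)=0$ and $c'$ is a smooth curve transverse to the stable axis of $hx$. Then
$$\lambda'f(u)=\phi_x^+(\lambda u)+O(|u|^{\beta+\gamma}).$$
The same holds for curves defined on one side of $0$. The estimate is uniform if $x$ lies in a block and $c$, $c'$ are $C^3$-close to the unstable axes.
\end{lemma}

\begin{proof}
Take the largest $n$ with $|\lambda A_nu|\leq1/2$. By Lemma \ref{curve}, the points $T^nc(u)$ and $\Phi_{T^nx}(\lambda A_nu,0)$ are at distance $O(e^{-\chi n+C\eps n})$. So their images under $h$ are at distance $O(e^{-\alpha\chi n+C\eps n})$ in the chart $\Phi'_{T^nx}$.

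By Lemma \ref{curve} for $c'$, the first image has horizontal coordinate $\lambda'A'_nf(u)+O(e^{-\chi'n+C\eps n})$. By (\ref{scale}), the second has horizontal coordinate $A_n'\phi_x^+(\lambda u)$. It remains to divide by $A_n'$.
\end{proof}

Until the end of Section \ref{secAB} we assume, for a contradiction, that $h_*\mu\neq\mu'$.

\begin{lemma}\label{nosmooth}
No function $\phi_x^\pm$, with $x\in X$, is a $C^1$ diffeomorphism on an interval.
\end{lemma}

\begin{proof}
Almost every point of the unstable axis of $x$ is forward generic for $\mu$. Almost every point of the unstable axis of $hx$ is forward generic for $\mu'$. If $\phi_x^+$ were a diffeomorphism on an interval, some point would be generic for both $h_*\mu$ and $\mu'$. The case of $\phi_x^-$ is symmetric.
\end{proof}

\section{Folds}

Let $f$ be a one-sided germ of homeomorphism fixing $0$. In logarithmic coordinates its graph is monotone. So it is described by the $1$-Lipschitz function $G_f$ defined near $+\infty$ by
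$$G_f(-\log|tf(t)|)=\log|f(t)/t|.$$
Write $f\approx\tilde f$ if $G_f(\tau+\tau_0)-G_{\tilde f}(\tau)$ has a finite limit as $\tau\to\infty$, for some $\tau_0$. This is an equivalence relation. It holds whenever $f(t)=(\lambda'+o(1))\tilde f(\lambda t)$ with $\lambda\lambda'\neq0$.

Put $f^{[k]}(t)=|f(\pm|t|^{1/k})|^k$, with the sign of the side where $f$ is defined. Then $G_{f^{[k]}}(\tau)=kG_f(\tau/k)$, so this operation preserves $\approx$.

\begin{lemma}\label{four}
For almost every $x$, neither one-sided germ $f$ of $\phi_x^+$ at $0$ satisfies $f\approx f^{[4]}$.
\end{lemma}

\begin{proof}
Let $x$ visit a fixed block with positive frequency, and suppose $f\approx f^{[4]}$. After translating the graph of $G=G_f$ we have $G(4\tau)=4G(\tau)+o(1)$. So the limit
$$G_\infty(\tau)=\lim_n4^{-n}G(4^n\tau)$$
exists, and $G-G_\infty$ tends to zero at infinity. The function $\dot G_\infty$ is bounded and invariant under $\tau\mapsto4\tau$. By continuity of translations in $L^1$,
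$$4^{-n}\int_{4^n}^{4^{n+1}}|\dot G_\infty(\tau+\sigma)-\dot G_\infty(\tau)|\,d\tau\to0$$
uniformly for bounded $\sigma$. Hence every set of positive lower density contains a sequence $\tau_j\to\infty$ along which $G(\tau_j+\cdot)-G(\tau_j)$ tends to a linear function.

Apply this to the union of the unit intervals around the numbers $\log|A_nA_n'|$, where $n$ runs over the visits to the block. By (\ref{scale}) and compactness, there is a point $w$ in the block such that $\phi_w^+$ is a multiple of a power function on one side of $0$. This contradicts Lemma \ref{nosmooth}.
\end{proof}

Let $z=\Phi_x(u_0,0)$ be an interior point of an unstable axis whose forward orbit meets $S$ exactly once. The {\it germ of $h$ at $z$} is $t\mapsto\phi_x^+(u_0+t)-\phi_x^+(u_0)$. Let $f_{\rm hit}$ and $f_{\rm miss}$ be its restrictions to the two sides given by Lemma \ref{direction}. We call $z$ a {\it fold} if
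\begin{equation}\label{fold}
f_{\rm hit}\approx f_{\rm miss}^{[2]}\qquad\text{and}\qquad f_{\rm miss}\not\approx f^{[4]}_{\rm miss}.
\end{equation}
Folds on stable axes are defined by time reversal.

\begin{proposition}\label{folds}
After removing a null set from $X$, we have the following.
\begin{itemize}
\item[A.] Every interior point of an unstable axis whose forward orbit meets $S$ is a fold. The same holds for stable axes and backward orbits.
\item[B.] Let $f$ and $\tilde f$ be the germs of $h$ at two folds, on axes of either kind. If $\tilde f(\lambda t)=\lambda'f(t)$ with $\lambda\lambda'\neq0$, then $t\mapsto\lambda t$ takes the hit side to the hit side.
\end{itemize}
\end{proposition}

\begin{proof}
For almost every $q\in S$, the forward orbit of $q$ does not return to $S$ and reaches the stable axis of a point $w$ as in Lemma \ref{four}. The preimages of the exceptional points $q$ form null subsets of countably many decreasing curves. The unstable manifolds through them fill a null set, which we remove.

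Now let $z$ be as in A, and let $q=T^kz$ be its first visit to $S$. Iterate the two curves of Lemma \ref{direction}.B until they start on the stable axis of $w$. They leave it on the same side. Their images under $h$ are the corresponding curves for $T'$. In the parametrizations of that lemma, $h$ acts on them, up to signs, as $|f_{\rm hit}(t^2)|^{1/2}$ and as $f_{\rm miss}$.

By Lemma \ref{germ} and (\ref{lower}), both germs are $\approx$ to the same one-sided germ of $\phi_w^+$. This gives (\ref{fold}). Stable axes are treated in the same way.

If the sides were exchanged in B, we would have
$$f_{\rm miss}\approx\tilde f_{\rm hit}\approx\tilde f_{\rm miss}^{[2]}\approx f_{\rm hit}^{[2]}\approx f^{[4]}_{\rm miss},$$
which contradicts (\ref{fold}).
\end{proof}

\section{One future, finitely many pasts}

Fix a block $\cK\subset X$ with $\mu(\cK)>0.99$. By Egorov's theorem there is a compact set $\cK_1\subset\cK$, with $\mu(\cK_1)>0.98$, on which the backward Birkhoff averages of $1_\cK$ converge uniformly.

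For $p,q\in S$ write $p\sim_+q$ if $p=q$, or if $T^mp$ and $T^nq$ lie on a common stable manifold for some $m,n\geq1$. Define $\sim_-$ with backward iterates and unstable manifolds. The classes of these relations are countable. Outside a countable set, $\sim_+$ is the union of the graphs of countably many {\it forward holonomies}. These are the maps $T^{-n}\circ{\rm hol}\circ T^m$, where ${\rm hol}$ is the stable holonomy between smooth arcs of $T^mS$ and $T^nS$. In the same way $\sim_-$ is given by countably many {\it backward holonomies}.

By Section \ref{facts} there is a set $S^*\subset S$ of full Lebesgue measure, which is a union of $\sim_+$ classes, such that each $p\in S^*$ has the following properties.
\begin{itemize}
\item[i.] The orbit of $p$ meets $S$ only at $p$.
\item[ii.] We have $T^mp=\Phi_x(0,y_0)$ and $T^{-\bar m}p=\Phi_{\bar x}(u_0,0)$ for some $m,\bar m\geq1$ and $|y_0|,|u_0|<1$. Here $x,\bar x\in X$ are nonperiodic, and they visit $\cK$ and $\cK_1$ with the expected frequencies in both time directions.
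\item[iii.] If a forward and a backward holonomy agree at $p$, then $p$ is a density point of the set where they agree.
\end{itemize}
Using arclength on $S$ and $S'$, let $h_p(u)=h(p+u)-h(p)$. The curve $T^m(p+u)$ is smooth and increasing, and it is mapped by $h$ into such a curve. So Lemma \ref{germ} and its time reversal give
\begin{equation}\label{two}
\begin{aligned}
\lambda'h_p(u)&=\phi^+_x(\lambda u)+O(|u|^{\beta+\gamma}),\\
\bar\lambda'h_p(u)&=\phi^-_{\bar x}(\bar\lambda u)+O(|u|^{\beta+\gamma}).
\end{aligned}
\end{equation}

\begin{proposition}\label{finite}
Each $\sim_+$ class in $S^*$ meets only finitely many $\sim_-$ classes.
\end{proposition}

\begin{lemma}[No small symmetries]\label{discrete}
There do not exist $C>0$, points $z_j\in\cK_1$, numbers $0\neq d_j\to0$ and $l_j\to1$, and affine maps $L'_j$, such that
$$\big|\phi^-_{z_j}(d_j+l_jv)-L_j'(\phi^-_{z_j}(v))\big|\leq C|v|^{\beta+\gamma}\quad\text{for all }|v|\leq1/C.$$
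\end{lemma}

\begin{proof}
Suppose they exist. By the choice of $\cK_1$ and by (\ref{scale}), for large $j$ there is a backward iterate $w_j\in\cK$ of $z_j$ such that
$$\phi^-_{z_j}(r_jv)=r_j'\phi^-_{w_j}(v),\qquad|d_j|^{1-\gamma/10}\leq|r_j|\leq|d_j|^{1-\gamma/5},\qquad |r_j'|\geq|r_j|^{\beta+\gamma/2}.$$
Let $\hat L_j(v)=d_j/r_j+l_jv$. Rescaling the hypothesis, we get affine maps $\hat L_j'$ with
\begin{equation}\label{sym}
\phi^-_{w_j}\circ\hat L_j=\hat L_j'\circ\phi^-_{w_j}+O(|d_j|^{2\gamma/5})\quad\text{on }[-1/2,1/2].
\end{equation}
We may assume $w_j\to w\in\cK$. Since $\hat L_j$ tends to the identity and $\phi_w^-$ is not constant, $\hat L_j'$ also tends to the identity.

Let $\delta_j$ be the distance from $(\hat L_j,\hat L_j')$ to the identity. Then $\delta_j\geq|d_j/r_j|\geq|d_j|^{\gamma/5}$, so the error in (\ref{sym}) is $o(\delta_j)$. Iterate (\ref{sym}) $\lfloor t/\delta_j\rfloor$ times and pass to a subsequence. For small $t\geq0$ we obtain, near $0$,
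$$\phi_w^-\circ e^{t\xi}=e^{t\xi'}\circ\phi^-_w,$$
where $\xi$ and $\xi'$ are affine vector fields, not both zero. Since $\phi^-_w$ is injective, it matches their zeros, and neither field vanishes identically. Away from the zeros, $\phi_w^-$ is then a smooth diffeomorphism. This contradicts Lemma \ref{nosmooth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Suppose the $\sim_+$ class of $p$ contains points $p_1,\dots,p_N$ in distinct $\sim_-$ classes, with $N$ arbitrarily large. Let $\bar x_i$ be the point given by ii for the past of $p_i$. All the $p_i$ have forward iterates on a common stable axis. So (\ref{two}) gives nonzero constants such that
$$\phi^-_{\bar x_i}(\lambda_iu)=\lambda_i'h_p(u)+O(|u|^{\beta+\gamma}).$$

Given a small $r>0$, rescale this identity with (\ref{scale}). Stop at the first backward iterate $z_i$ of $\bar x_i$ for which $\lambda_ir$ has become a number $\hat\lambda_i$ with $|\hat\lambda_i|\geq1$. Then $|\hat\lambda_i|\leq e^{2\chi}$. Put $\rho=e^{-2\chi}$. As $r\to0$ we get
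\begin{equation}\label{common}
\phi^-_{z_i}(\hat\lambda_iv)=\hat\lambda_i'\,\frac{h_p(rv)}{h_p(r\rho)}+o(1)|v|^{\beta+\gamma},\qquad|v|\leq\rho.
\end{equation}
Taking $v=\rho$ shows that $|\hat\lambda_i'|$ is bounded away from $0$ and $\infty$, independently of $N$, if $z_i\in\cK$ and $r$ is small enough.

For each $i$, the set of values of $-\log r$ with $z_i\in\cK_1$ has lower density greater than $0.9$. So there are arbitrarily small $r$ for which at least half of the $z_i$ lie in $\cK_1$. Let $N\to\infty$ and apply the pigeonhole principle to the pairs $(z_i,\hat\lambda_i)$. We find two of these points, $z,\tilde z\in\cK_1$, with $d(z,\tilde z)\to0$ and
\begin{equation}\label{pair}
\phi^-_{\tilde z}(lv)=l'\phi_z^-(v)+O(|v|^{\beta+\gamma}),\qquad l\to1.
\end{equation}
Here the constants do not depend on $N$.

The unstable axis of $\tilde z$ crosses the stable axis of $z$ at a point $\Phi_z(0,d)$, with $d\to0$. We have $d\neq0$, because the two points $p_i$ involved are not $\sim_-$ equivalent. Apply the time reversal of Lemma \ref{germ} at $\tilde z$ to the curve $v\mapsto\Phi_z(0,d+v)$. It gives
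$$\lambda'\big(\phi^-_z(d+v)-\phi_z^-(d)\big)=\phi^-_{\tilde z}(\lambda v)+O(|v|^{\beta+\gamma}),$$
with uniform constants and $\lambda,\lambda'\to1$. Combined with (\ref{pair}), this contradicts Lemma \ref{discrete}.
\end{proof}

\section{Holonomies and their jumps}

Fix $p\in S^*$ and any choice of the data in ii. If $q\sim_+p$, then for large $n$ the orbit of $q$ meets the stable axis of $T^nx$ at the point with coordinate $B_n(y_0+t^+(q))$. The number $t^+(q)$ does not depend on $n$, because (\ref{normal}) is linear on the axis. It vanishes only for $q=p$.

If $q\sim_-p$, define $t^-(q)$ in the same way, using the unstable axes along the backward orbit of $\bar x$. The orbit of $hq$ defines numbers $t'^{\pm}(q)$ in the charts $\Phi'$.

\begin{proposition}[Hidden reflection]\label{affine}
Suppose some $q\neq p$ satisfies $q\sim_+p$ and $q\sim_-p$. Then there are $\nu,\nu'\neq0$ such that, for all such $q$,
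$$t^-(q)=\nu\,t^+(q),\qquad t'^-(q)=\nu'\,t'^+(q).$$
Moreover the map $y_0+t\mapsto u_0+\nu t$ takes the hit side of the fold $T^mp$ to the miss side of the fold $T^{-\bar m}p$.
\end{proposition}

\begin{proof}
\noindent{\it Choice of scales.} For $r>0$ let $n$ be the first time with $r|A_n|\geq1$. Define $\bar n$ in the same way for the backward orbit of $\bar x$. Each of the conditions $T^nx\in\cK$ and $T^{-\bar n}\bar x\in\cK$ holds for a set of values of $-\log r$ of lower density greater than $0.9$. So we can choose a sequence $r\to0$ along which
$$T^nx\to w\in\cK,\qquad rA_n\to\sigma\neq0,\qquad A_nB_n\to b>0,\qquad P_n\to P,$$
and the backward data converge too, with limits $\bar w$, $\bar\sigma$, and so on. In particular $|B_n|\asymp r$.

By (\ref{scale}) and (\ref{two}), the forward and backward expansion factors for $T'$ have a ratio with a finite nonzero limit, and
\begin{equation}\label{match}
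\phi^-_{\bar w}(\bar\lambda\bar\sigma v)={\rm const}\cdot\phi_w^+(\lambda\sigma v)\quad\text{for small }v.
\end{equation}

Let $(e(u),1)$ span $E^s$ at the point $(u,0)$ of the chart $\Phi_w$, and put
$$Y^+(v)=\frac{b}{\lambda\sigma^2}\,P(\lambda\sigma v)\,e(\lambda\sigma v).$$
By Lemma \ref{direction} and Proposition \ref{folds}, the function $Y^+$ is defined and continuous outside a countable dense set of folds. At each fold it has a nonzero jump. A clockwise turn increases $e$, so the jump from the miss side to the hit side has the sign of $\lambda$.

Define $Y^-$ symmetrically, with $(1,\bar e)$ spanning $E^u$ along the stable axis of $\bar w$. A counterclockwise turn increases $\bar e$, so the jumps of $Y^-$ from the miss side to the hit side have the sign of $\bar\lambda$. Note that $Y^\pm$ do not depend on $q$.\\

\noindent{\it Second order expansion.} Take $q$ as in the statement. By iii, a forward and a backward holonomy sending $p$ to $q$ agree on a set $E$ with density point $p$. Call their common restriction $H$.

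Fix a small $v$ at which $Y^+$ and $Y^-$ are both defined. Along our sequence choose $u$ with $p+u\in E$ and $u/r\to v$. Put $\tilde u=H(p+u)-q$. The forward orbits of $p+u$ and $q+\tilde u$ approach each other at rate $\Lambda^{-1}$. So, from some fixed time on, both stay in the charts along the orbit of $x$ until time $n$.

Apply (\ref{expansion}) to the two curves, with tildes for the curve through $q$. In the chart at $T^nx$, the vertical coordinates of the two points differ by
$$B_n\big(t^+(q)P(\lambda\sigma v)+o(1)\big).$$
By Lemma \ref{direction}.A, the horizontal difference is $e(\lambda\sigma v)+o(1)$ times the vertical one. Dividing by $\lambda A_n$ we get
$$\frac{\tilde\lambda}{\lambda}\,\tilde u\,e^{\tilde k_n\tilde u+B_n\tilde Z_n(A_n\tilde u)}-u\,e^{k_nu+B_nZ_n(A_nu)}=r^2\big(t^+(q)Y^+(v)+o(1)\big).$$
Pass to a subsequence along which $Z_n$ and $\tilde Z_n$ converge uniformly. Since $k_n$ and $\tilde k_n$ are $O(e^{3\eps n})$, expanding the exponentials gives
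\begin{equation}\label{second}
\frac{\tilde\lambda}{\lambda}\,\tilde u=u+k^+_ru^2+r^2\big(t^+(q)Y^+(v)+U^+(v)+o(1)\big).
\end{equation}
Here $k_r^+$ does not depend on $v$, and $U^+$ is continuous.

Since $H$ is also a backward holonomy, the same formula holds with $k_r^-$, $t^-(q)Y^-$ and $U^-$. The left hand side is the same in both formulas, because in each of them the coefficient of $\tilde u$ is $\lim u/\tilde u$. Subtracting, we see first that $k_r^+-k_r^-$ converges. We then conclude that
\begin{equation}\label{cont}
t^+(q)Y^+-t^-(q)Y^-\ \text{ extends continuously to a neighbourhood of }0.
\end{equation}
This neighbourhood does not depend on $q$.\\

\noindent{\it Comparing jumps.} Fix a point $v_0$ of this neighbourhood where $Y^+$ jumps. By (\ref{cont}) the function $Y^-$ also jumps at $v_0$, and $t^-(q)/t^+(q)$ is the ratio $\nu$ of the two jumps. So it does not depend on $q$. The point $v_0$ corresponds to a fold on both axes. By (\ref{match}) and Proposition \ref{folds}.B, the two hit sides are the same side of $v_0$. Therefore
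\begin{equation}\label{sign}
\lambda\,t^+(q)\ \text{ and }\ \bar\lambda\,t^-(q)\ \text{ have the same sign.}
\end{equation}

Now repeat the expansion for $T'$ at $hp$, with the scales $1/|A'_n|$, the set $h(E)$ and the map $hHh^{-1}$. We used the density of $E$ only to know that its magnifications become dense. This is also true for $h(E)$, because the magnifications of $h_p$ converge uniformly to a homeomorphism. Lemma \ref{direction}.C again provides nonzero jumps, and we obtain $\nu'$.\\

\noindent{\it The two sides.} Let $\varsigma=\pm1$ be the orientation of the pair formed by $\partial_s$ and a vector pointing into $M$ at $p$. The maps $T^m$ and $T^{-\bar m}$ are orientation preserving homeomorphisms on a neighbourhood of $p$ in $M$. The hit sides of the two folds are the sides covered by the images of this neighbourhood.

In the chart $\Phi_x$, the image of $\partial_s$ has horizontal component of the sign of $\lambda$. So $y_0+t$ is on the hit side when $\lambda t$ has sign $\varsigma$. In the chart $\Phi_{\bar x}$, the image of $\partial_s$ has {\it vertical} component of the sign of $\bar\lambda$. So $u_0+t$ is on the hit side when $\bar\lambda t$ has sign $-\varsigma$. The last assertion now follows from (\ref{sign}).
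\end{proof}

\section{Conjugacies preserve the Liouville measure}\label{secAB}

\begin{proof}[Proof of Theorem \ref{main} ($A\implies B$)]
We are still assuming that $h_*\mu\neq\mu'$. Take a point of $S^*$ and let $x$ be given by ii. Forward iterates of points of $S$ are dense in the stable axis of $x$, and all these points of $S$ lie in one $\sim_+$ class. Colour each iterate by the $\sim_-$ class of the point it comes from.

By Proposition \ref{finite} there are finitely many colours. So one colour is dense in some open interval of the axis. Choose a point $T^mp=\Phi_x(0,y_0)$ of this colour in that interval, and apply Proposition \ref{affine} to $p$.

A dense set of small numbers $t$ have the form $t=t^+(q)$, with $q\sim_+p$ and $q\sim_-p$. For these $t$ we have $t^-(q)=\nu t$. By (\ref{scale}), the identity $t'^-(q)=\nu't'^+(q)$ then reads
$$\phi^+_{\bar x}(u_0+\nu t)-\phi^+_{\bar x}(u_0)=\nu'\big(\phi^-_x(y_0+t)-\phi_x^-(y_0)\big).$$
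By continuity this holds for all small $t$. These are the germs of $h$ at two folds, and $t\mapsto\nu t$ takes the hit side to the miss side. This contradicts Proposition \ref{folds}.B.
\end{proof}

\section{Topological classes are homothety classes}\label{secBC}

We now assume B and follow Otal \cite{otal}; see also \cite{cff}. Finamore and Leguil \cite{fl} adapted his method to the double of a flat table. Rescale $g'$ so that $\partial Q$ and $\partial Q'$ have the same length. Then $h$ takes the measure $|\omega|$ to $|\omega'|$.

\subsection{The marking}
Let $\tilde Q$ be the universal cover of $Q$. We call its boundary components {\it walls}. By the Gauss--Bonnet formula $Q$ has negative Euler characteristic. So $\pi_1(Q)$ is free and nonabelian, and distinct walls have distinct stabilizers.

\begin{lemma}\label{marking}
There is a homeomorphism $f\colon Q\to Q'$, with a lift $\tilde f$, such that $h$ lifts to an equivariant conjugacy between the collision maps of $\tilde Q$ and $\tilde Q'$. This conjugacy takes vectors on a wall $W$ to vectors on $\tilde f(W)$.
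\end{lemma}

\begin{proof}
A {\it chord} is a maximal oriented geodesic segment, continued through tangencies. We view it as an arc in the unit tangent bundle $UQ$. Its contacts form a piece of orbit $x,Tx,\dots,T^kx$ in which exactly the intermediate points lie in $S$. So $h$ induces a bijection between chords.

Let $\ell(v)$ be the chord through $v\in UQ$. If $v_j\to v$, then the arcs $h(\ell(v_j))$ accumulate inside $h(\ell(v))$. Hence the lifts of $h(\ell(v))$ to the universal cover of $UQ'$ are the fibres of a covering space of $UQ$. Its pullback to the universal cover of $UQ$ has a section, which is constant along lifted chords. This gives a map between lifted chords that is equivariant under a homomorphism $\pi_1(UQ)\to\pi_1(UQ')$. The same construction for $h^{-1}$ gives its inverse.

The centre of $\pi_1(UQ)=\pi_1(Q)\times\mathbb Z$ is generated by the fibre. So our map descends to a bijection between the chords of $\tilde Q$ and of $\tilde Q'$, equivariant under an isomorphism $\pi_1(Q)\to\pi_1(Q')$. It acts continuously on contacts, so it takes walls to walls. On each wall, the incoming and the outgoing vectors define two lifts of $h$. These agree on tangent vectors, so they coincide. Thus the lift commutes with the collision maps.

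The isomorphism preserves peripheral subgroups. By the Dehn--Nielsen--Baer theorem \cite{zvc} it is induced by a homeomorphism $f$. Walls are determined by their stabilizers, so $\tilde f$ matches them as required.
\end{proof}

We orient $Q'$ so that $f$ preserves orientation.

\subsection{The double}
Let $N$ be the double of $Q$. Its curvature is $K\,dA$ in the two copies of $Q$ and $-2\kappa\,ds$ along $\partial Q$. So its universal cover $\tilde N$ is a CAT(0) plane. It is a tree of copies of $\tilde Q$, glued by reflections along walls. Extend $\tilde f$ to $\tilde N$ by reflections.

A {\it regular geodesic} is an oriented geodesic of $\tilde N$ that meets walls only transversally. These are the unfolded billiard orbits without tangencies. By (\ref{exp}), each of them is determined by the sequence of walls it crosses. Regular geodesics carry the Liouville measure. It equals $|\omega|$ on those crossing a wall in a given direction. It equals $\sin\theta\,dt\,d\theta$ on those crossing a regular geodesic at arclength $t$ and angle $\theta\in(0,\pi)$.

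Lemma \ref{marking} gives a homeomorphism $L\mapsto L'$ between the spaces of regular geodesics, where $L'$ crosses the $\tilde f$-images of the walls crossed by $L$. It is equivariant, commutes with reversal and preserves the Liouville measure.

Two regular geodesics that share an end of the tree do not cross, by convexity of the distance. Otherwise they cross exactly when their ends are linked. So $L\mapsto L'$ preserves crossings and their signs. For the same reason it preserves the order in which two disjoint geodesics cross a third one.

\begin{lemma}\label{angles}
The map $L\mapsto L'$ preserves angles.
\end{lemma}

\begin{proof}
Modulo $\pi_1(N)$, a positively crossing pair of geodesics is given by a vector $v\in UN$ and an angle $\theta\in(0,\pi)$. The product of the two Liouville measures becomes $\sin\theta\,d\theta\,dv$. Let $\theta'(v,\theta)$ be the angle of the image pair. Since this finite measure is preserved,
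\begin{equation}\label{mean}
\iint(\sin\theta'-\sin\theta)\sin\theta\,d\theta\,dv=0.
\end{equation}

Put $D(\theta)=\int(\theta'(v,\theta)-\theta)\,dv$. The measure $dv$ is invariant under rotations, so reversal gives $D(\pi-\theta)=-D(\theta)$. The images of three concurrent geodesics bound a possibly degenerate triangle, whose angles add up to at most $\pi$. Hence
$$D(\theta_1)+D(\theta_2)+D(\theta_3)\leq0\quad\text{if }\ \theta_1+\theta_2+\theta_3=\pi.$$
Integrate this over the simplex with the weight $\sin\theta_1\sin\theta_2\sin\theta_3$. Each marginal of the weight is $\frac12\sin\theta\,((\pi-\theta)\cos\theta+\sin\theta)$. Its odd part under $\theta\mapsto\pi-\theta$ is $\frac\pi4\sin\theta\cos\theta$. So
$$\iint(\theta'-\theta)\cos\theta\sin\theta\,d\theta\,dv\leq0.$$
On the other hand $\sin\theta'-\sin\theta\leq(\theta'-\theta)\cos\theta$, with equality only if $\theta'=\theta$. By (\ref{mean}) we get $\theta'=\theta$ almost everywhere, and then everywhere by continuity.
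\end{proof}

\begin{proof}[Proof of Theorem \ref{main} ($B\implies C$)]
Fix a regular geodesic $L$. By Lemma \ref{angles}, on the geodesics crossing $L$ our map has the form $(t,\theta)\mapsto(t'(t,\theta),\theta)$. It preserves $\sin\theta\,dt\,d\theta$. Two geodesics crossing $L$ at the same angle are disjoint, by the Gauss--Bonnet formula, so $t'$ is increasing in $t$. It follows that $t'(t,\theta)=t+u(\theta)$ almost everywhere, for some function $u$.

Suppose $u$ is not almost everywhere constant, and take typical angles with $u(\theta_1)\neq u(\theta_2)$. Choose a typical $t$ so that $L'$ crosses a wall strictly between $t+u(\theta_1)$ and $t+u(\theta_2)$. Then $L'$ and the images of the geodesics $(t,\theta_1)$ and $(t,\theta_2)$ bound a triangle whose angles add up to $\pi$. This triangle contains an arc of a wall in its interior, so its total curvature is negative. This contradicts the Gauss--Bonnet formula.

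So $u$ is constant. By continuity, the regular geodesics through a point $o\in\tilde N$ are mapped to geodesics through a single point $\tilde F(o)$. All but countably many directions at $o$ are regular, so $\tilde F$ is defined everywhere. It is an equivariant bijection, and it preserves arclength along every regular geodesic.

Any two points can be joined by a broken line of regular segments whose length is arbitrarily close to their distance. Indeed it is enough to choose the vertices generically. So $\tilde F$ is $1$-Lipschitz. The same holds for its inverse, and $\tilde F$ is an isometry.

The walls carry the singular part of the curvature, so $\tilde F$ takes walls to walls. By equivariance it takes $W$ to $\tilde f(W)$. Hence it takes $\tilde Q$ to $\tilde Q'$ and descends to an isometry $F\colon Q\to Q'$. This map is smooth by the Myers--Steenrod theorem, and smooth up to the boundary by normal coordinates. By construction $DF=h$ on the vectors whose orbits miss $S$, and these are dense in $M$.
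\end{proof}

\begin{corollary}
The homeomorphisms of $M$ that commute with $T$ are exactly those induced by isometries of $Q$. Every deformation of a dispersing table inside its topological class consists of homothetic tables.
\end{corollary}

\begin{remark}
Finite horizon was used in Proposition \ref{holder}, and dimension two was used throughout. We do not treat tables with infinite horizon or in higher dimensions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bdkl} P. B\'alint, J. De Simoi, V. Kaloshin and M. Leguil. Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards. {\it Comm. Math. Phys.} 374, 2020.

\bibitem{bf} T. Bedford and A. M. Fisher. Ratio geometry, rigidity and the scenery process for hyperbolic Cantor sets. {\it Ergodic Theory Dynam. Systems} 17, 1997.

\bibitem{bialy} M. Bialy. Convex billiards and a theorem by E. Hopf. {\it Math. Z.} 214, 1993.

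\bibitem{bt} J. Bobok and S. Troubetzkoy. Does a billiard orbit determine its (polygonal) table? {\it Fund. Math.} 212, 2011.

\bibitem{bsc} L. Bunimovich, Ya. Sinai and N. Chernov. Markov partitions for two-dimensional hyperbolic billiards. {\it Russian Math. Surveys} 45, 1990.

\bibitem{ccdlo} A. Calderon, S. Coles, D. Davis, J. Lanier and A. Oliveira. How to hear the shape of a billiard table. arXiv:1806.09644.

\bibitem{cm} N. Chernov and R. Markarian. {\it Chaotic billiards}. Amer. Math. Soc., 2006.

\bibitem{croke} C. Croke. Rigidity for surfaces of nonpositive curvature. {\it Comment. Math. Helv.} 65, 1990.

\bibitem{cff} C. Croke, A. Fathi and J. Feldman. The marked length-spectrum of a surface of nonpositive curvature. {\it Topology} 31, 1992.

\bibitem{dkl} J. De Simoi, V. Kaloshin and M. Leguil. Marked length spectral determination of analytic chaotic billiards with axial symmetries. {\it Invent. Math.} 233, 2023.

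\bibitem{dels} M. Duchin, V. Erlandsson, C. Leininger and C. Sadanand. You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces. {\it Comment. Math. Helv.} 96, 2021.

\bibitem{els} V. Erlandsson, C. Leininger and C. Sadanand. Hyperbolic cone metrics and billiards. {\it Adv. Math.} 409, 2022.

\bibitem{fierobe} C. Fierobe. Lazutkin coordinates and the conjugation problem for billiard maps. arXiv:2503.19550.

\bibitem{fl} D. Finamore and M. Leguil. A CAT(0)-approach to the marked length spectral rigidity of Sinai billiards. arXiv:2510.18983.

\bibitem{gromov} M. Gromov. Three remarks on geodesic dynamics and fundamental group. {\it Enseign. Math.} 46, 2000.

\bibitem{glp} C. Guillarmou, T. Lefeuvre and G. Paternain. Marked length spectrum rigidity for Anosov surfaces. {\it Duke Math. J.} 174, 2025.

\bibitem{hochman} M. Hochman. Geometric rigidity of $\times m$ invariant measures. {\it J. Eur. Math. Soc.} 14, 2012.

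\bibitem{hk} S. Hurder and A. Katok. Differentiability, rigidity and Godbillon--Vey classes for Anosov flows. {\it Publ. Math. IH\'ES} 72, 1990.

\bibitem{kasa} B. Kalinin and V. Sadovskaya. Normal forms for non-uniform contractions. {\it J. Mod. Dyn.} 11, 2017.

\bibitem{kk} V. Kaloshin and C. E. Koudjinan. On some invariants of Birkhoff billiards under conjugacy. arXiv:2105.14640.

\bibitem{kaso} V. Kaloshin and A. Sorrentino. On conjugacy of convex billiards. arXiv:1203.1274.

\bibitem{ks} A. Katok and J.-M. Strelcyn. {\it Invariant manifolds, entropy and billiards; smooth maps with singularities}. Lecture Notes in Math. 1222, Springer, 1986.

\bibitem{kss} A. Kr\'amli, N. Sim\'anyi and D. Sz\'asz. Dispersing billiards without focal points on surfaces are ergodic. {\it Comm. Math. Phys.} 125, 1989.

\bibitem{lm} Y. Lima and C. Matheus. Symbolic dynamics for non-uniformly hyperbolic surface maps with discontinuities. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 51, 2018.

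\bibitem{nakai} I. Nakai. Separatrices for nonsolvable dynamics on $(\mathbb C,0)$. {\it Ann. Inst. Fourier} 44, 1994.

\bibitem{otal} J.-P. Otal. Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative. {\it Ann. of Math.} 131, 1990.

\bibitem{palis} J. Palis. A differentiable invariant of topological conjugacies and moduli of stability. {\it Ast\'erisque} 51, 1978.

\bibitem{rebelo} J. Rebelo. Ergodicity and rigidity for certain subgroups of ${\rm Diff}^\omega(S^1)$. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 32, 1999.

\bibitem{sinai} Ya. Sinai. Dynamical systems with elastic reflections. {\it Russian Math. Surveys} 25, 1970.

\bibitem{vetier} A. Vetier. Sinai billiard in potential field (construction of stable and unstable fibers). {\it Colloq. Math. Soc. J\'anos Bolyai} 36; and Sinai billiard in potential field (absolute continuity). {\it Proc. 3rd Pannonian Symp. Math. Statist.}, 1982.

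\bibitem{zvc} H. Zieschang, E. Vogt and H.-D. Coldewey. {\it Surfaces and planar discontinuous groups}. Lecture Notes in Math. 835, Springer, 1980.

\end{thebibliography}

\end{document}
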